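\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{tikz}

\DeclareMathOperator{\chr}{chr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\def\epsilon{\varepsilon}
\def\R{\mathbb{R}}

\title{On the Colin de Verdi\`ere Number of Graphs on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
For a closed surface $\Sigma$, let $\mu(\Sigma)$ be the largest Colin de Verdi\`ere number of a graph embedded in $\Sigma$, and let $m(\Sigma)$ be the largest multiplicity of the second eigenvalue of a Schr\"odinger operator on $\Sigma$.
A conjecture of Colin de Verdi\`ere from the 1980s predicts that both are determined by the largest clique embedded in $\Sigma$, and so have order $\sqrt{g}$, where $g$ is the Euler genus.
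We show that this prediction fails by a polynomial factor, proving that $m(\Sigma) \geq \mu(\Sigma) \geq (1-o(1))(g/2)^{2/3}$.
This improves the lower bound $\Omega(\sqrt{g})$, and disproves the conjecture on every surface of sufficiently large genus.
\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple, and all surfaces are closed and connected.
For a graph $G$, let $\mathcal{S}(G)$ be the space of real symmetric matrices $M$, indexed by $V(G)$, such that $M_{uv}=0$ whenever $u$ and $v$ are distinct and non-adjacent.
Let $\mathcal{O}(G)$ be the set of $M \in \mathcal{S}(G)$ such that $M_{uv}<0$ for every edge $uv$.
A matrix $M \in \mathcal{O}(G)$ has the \emph{strong Arnold property} if $X=0$ is the only symmetric matrix that satisfies $MX=0$ and vanishes on the diagonal and on the edges of $G$.
The \emph{Colin de Verdi\`ere number} $\mu(G)$ is the largest corank of a matrix in $\mathcal{O}(G)$ that has the strong Arnold property and exactly one negative eigenvalue, counted with multiplicity.

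Colin de Verdi\`ere \cite{CdV90} proved that $\mu$ is minor-monotone, that $\mu(K_n)=n-1$, and that $\mu(G)\leq 3$ if and only if $G$ is planar. See \cite{HLS} for a survey.
The parameter grew out of a problem in spectral geometry.
For a surface $\Sigma$, let $m(\Sigma)$ be the largest multiplicity of the second smallest eigenvalue of a Schr\"odinger operator $-\Delta+V$ on $\Sigma$, taken over all smooth Riemannian metrics and all smooth real potentials $V$.
Let $\mu(\Sigma)$ be the maximum of $\mu(G)$ over all graphs $G$ that embed in $\Sigma$.
Let $\chr(\Sigma)$ be the order of the largest clique that embeds in $\Sigma$.
Colin de Verdi\`ere \cite{CdV87,CdV90} showed that every surface satisfies
\begin{equation}\label{Eq: Sandwich}
\chr(\Sigma)-1 \leq \mu(\Sigma) \leq m(\Sigma),
\end{equation}
and he conjectured \cite{CdV86,CdV87} that $m(\Sigma)=\chr(\Sigma)-1$.
If $\Sigma$ has Euler genus $g$, then Heawood's bound gives $\chr(\Sigma) \leq (7+\sqrt{24g+1})/2$.
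So the conjecture predicts that $\mu(\Sigma)$ and $m(\Sigma)$ are both $O(\sqrt{g})$.

The first upper bound on the multiplicity is due to Cheng \cite{Cheng}, and is quadratic in $g$.
Besson \cite{Besson} gave a linear bound, and S\'evennec \cite{Sevennec} later showed that $m(\Sigma)\leq g+3$ when $g \geq 3$, which completed the proof of the conjecture for $g\leq 5$.
Lanuel and Lazarus \cite{LL} gave a combinatorial proof that $\mu(\Sigma)=O(g)$.
For Laplacians of negatively curved surfaces with bounded geometry, Letrouit and Machado \cite{LM} obtained a sublinear bound.

Less is known about lower bounds.
Colbois and Colin de Verdi\`ere \cite{CC} showed that multiplicity $\Omega(\sqrt{g})$ occurs even for Laplacians of hyperbolic surfaces.
Fortier Bourque, Gruda-Mediavilla, Petri, and Pineault \cite{FGPP} found the first counterexamples to the exact formula $m(\Sigma)=\chr(\Sigma)-1$.
These are two hyperbolic surfaces, with $10$ and $17$ handles, whose multiplicities are $16$ and $21$ rather than the predicted $13$ and $16$.
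These examples do not address the order of growth.
To our knowledge, it has remained open whether $\mu(\Sigma)$ and $m(\Sigma)$ are $O(\sqrt{g})$.

We prove that neither of them is.

\begin{theorem}\label{Thm: Main}
Let $\Sigma$ be a surface, orientable or not, with Euler genus $g$.
If $q$ is a prime and $2q^3+2q^2\log_2(q)<g$, then $\mu(\Sigma)\geq q^2-1$.
Consequently, as $g\rightarrow\infty$,
$$
m(\Sigma) \geq \mu(\Sigma) \geq (1-o(1))\Big(\frac{g}{2}\Big)^{2/3}.
$$
\end{theorem}

Hence the conjecture is false for all but finitely many surfaces, and it cannot be repaired by a constant factor.
Since a graph with Euler genus $g$ has only clique minors of order $O(\sqrt{g})$, Theorem~\ref{Thm: Main} also gives $K_t$-minor-free graphs with $\mu(G)=\Omega(t^{4/3})$.

Part of our construction resembles the method by which Clow \cite{Clow} showed that the oriented chromatic number of a surface is far larger than its Heawood number.
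A graph can act as a clique of order $n$ while having only $O(n\log n)$ edges, because pairs of vertices can be told apart by short paths rather than by edges, see Kostochka, \L uczak, Simonyi, and Sopena \cite{KLSS}.
Euler's formula then places this graph on a surface of Euler genus $O(n\log n)$.
The simplest example has about $\log_2(n)$ hub vertices, each joined to all $n$ other vertices with signs given by one binary digit.
Our graph has a similar skeleton, and we bound its genus in the same way.
We then replace every hub by a planar network, which costs no genus and supplies a free parameter for each of the $\binom{n}{2}$ pairs.
The signs allow the contributions of these networks to cancel, and an affine plane provides the signs.

Three other ingredients have precedents.
Kalu\v{z}a and Tancer \cite{KT} used incidence graphs of projective planes to separate $\mu$ from related parameters.
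These graphs have a second eigenvalue with multiplicity of order $q^2$, but they have too few edges for the strong Arnold property, and their Colin de Verdi\`ere number is only $O(q^{3/2})$.
That a planar network with $n$ boundary vertices can have $\binom{n}{2}$ independent response parameters is known from the theory of electrical networks \cite{CGV,CIM}. We prove the variant that we need directly.
Finally, preserving a multiple eigenvalue by transversality is the method of Arnold and Colin de Verdi\`ere \cite{CdV90}.

Section~2 collects some standard tools.
In Section~3 we construct a sparse graph with a matrix of large corank, and in Section~4 we construct the planar networks.
These are combined in Section~5 to prove Theorem~\ref{Thm: Main}.
Section~6 lists some open problems.

\section{Preliminaries}

We refer to \cite{MT} for background on embeddings.
The \emph{Euler genus} of a surface is $2$ minus its Euler characteristic.
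If $G=(V,E)$ is connected, then any choice of a cyclic order of the edges at each vertex defines a $2$-cell embedding of $G$ in an orientable surface.
This embedding has at least one face, so by Euler's formula the surface has Euler genus at most
\begin{equation}\label{Eq: Euler}
|E|-|V|+1.
\end{equation}

We write $\Sym_n$ for the space of real symmetric $n\times n$ matrices, and $I$ for an identity matrix of any size.
Vectors indexed by $V(G)$ are treated as functions on $V(G)$.
If $A$ and $C$ are symmetric and $C$ is invertible, then
\begin{equation}\label{Eq: Schur}
\begin{pmatrix} I & 0\\ -C^{-1}B & I\end{pmatrix}^{T}
\begin{pmatrix} A & B^T\\ B & C\end{pmatrix}
\begin{pmatrix} I & 0\\ -C^{-1}B & I\end{pmatrix}
=
\begin{pmatrix} A-B^TC^{-1}B & 0\\ 0 & C\end{pmatrix}.
\end{equation}
The matrix $A-B^TC^{-1}B$ is the \emph{Schur complement} of $C$.
By Sylvester's law of inertia, congruent symmetric matrices have the same corank and the same number of negative eigenvalues.

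We will verify the strong Arnold property using the following well known criterion.

\begin{lemma}\label{Lemma: SAP}
Let $M\in\mathcal{O}(G)$, and let $Y$ be a matrix whose $n$ columns form a basis of $\ker M$.
If the map $S\mapsto Y^TSY$ from $\mathcal{S}(G)$ to $\Sym_n$ is surjective, then $M$ has the strong Arnold property.
\end{lemma}

\begin{proof}
Let $X$ be a symmetric matrix with $MX=0$ that vanishes on the diagonal and on the edges of $G$.
As $X$ is symmetric and its columns lie in $\ker M$, we can write $X=YWY^T$ with $W\in\Sym_n$.
For all $S\in\mathcal{S}(G)$ we have $0=\tr(XS)=\tr(WY^TSY)$.
Choosing $S$ with $Y^TSY=W$ gives $\tr(W^2)=0$. Hence $W=0$ and $X=0$.
\end{proof}

A \emph{regular zero} of a smooth map $F$ between Eu\-clid\-e\-an spaces is a point $\theta$ such that $F(\theta)=0$ and the derivative $DF(\theta)$ is surjective.
We say that $F_t\rightarrow F$ \emph{in $C^1$} on a set if the maps and their first derivatives converge uniformly on that set.
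The next lemma is a standard form of the implicit function theorem.

\begin{lemma}\label{Lemma: Regular Zero}
Let $\theta_0$ be a regular zero of $F$, and suppose that the smooth maps $F_t$ converge to $F$ in $C^1$ on a neighbourhood $\Omega$ of $\theta_0$ as $t\rightarrow 0^+$.
Then $F_t$ has a regular zero in $\Omega$ for all sufficiently small $t>0$.
\end{lemma}

\begin{proof}
After restricting all maps to a suitable affine subspace through $\theta_0$, we may assume that $L=DF(\theta_0)$ is invertible.
Choose a closed ball in $\Omega$, with centre $\theta_0$ and radius $r>0$, on which $\|I-L^{-1}DF\|\leq 1/4$.
For small $t$ we have $\|I-L^{-1}DF_t\|\leq 1/2$ on this ball, and $\|L^{-1}F_t(\theta_0)\|\leq r/2$.
Thus $\theta\mapsto\theta-L^{-1}F_t(\theta)$ is a contraction of the ball into itself.
Its fixed point is a zero of $F_t$ at which $DF_t$ is invertible.
\end{proof}

\section{Sparse Graphs with Antipodal Kernels}

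In this section we construct the part of our graph that accounts for almost all of its genus.
The strong Arnold property is not required at this stage.

Let $H$ be a connected graph.
We call a matrix $M\in\mathcal{O}(H)$ \emph{$n$-antipodal} if it has exactly one negative eigenvalue, and there are $2n$ distinct vertices $a_1,\dots,a_n,b_1,\dots,b_n$ such that
\begin{enumerate}
\item the map $f\mapsto(f(a_1),\dots,f(a_n))$ is a bijection from $\ker M$ to $\R^n$, and
\item $f(b_i)=-f(a_i)$ for all $f\in\ker M$ and all $1\leq i\leq n$.
\end{enumerate}
So each coordinate of the kernel can be read off at a vertex, with either sign.

\begin{lemma}\label{Lemma: Core}
For every prime $q$, there is a connected graph $H_q$ with $3q^2+2q$ vertices and $2q^3+q^2-q$ edges such that $\mathcal{O}(H_q)$ contains a $(q^2-1)$-antipodal matrix.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ and $\mathcal{L}$ be the sets of points and lines of the affine plane $\mathbb{F}_q^2$.
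Then $|\mathcal{P}|=q^2$, and $\mathcal{L}$ consists of $q+1$ parallel classes of $q$ lines each.
Every line has $q$ points, and lines from different classes have exactly one common point.
Let $\mathcal{L}'=\{\ell':\ell\in\mathcal{L}\}$ be a disjoint copy of $\mathcal{L}$.

The graph $H_q$ has vertex set $\mathcal{P}\cup\mathcal{L}\cup\mathcal{L}'$.
Join each line to each of its points by an edge of weight $1$.
Join each $\ell'\in\mathcal{L}'$ to each of the $q-1$ lines that are parallel to $\ell$ and distinct from $\ell$, by an edge of weight $w=q^{-1/2}$.
Then $H_q$ is connected, it has $3q^2+2q$ vertices, and it has $(q^2+q)(2q-1)=2q^3+q^2-q$ edges.

Let $A$ be the weighted adjacency matrix of $H_q$, and let $C$ be its submatrix with rows $\mathcal{L}$ and columns $\mathcal{P}\cup\mathcal{L}'$.
As these two sets form a bipartition of $H_q$, the positive eigenvalues of $A$ are the square roots of the positive eigenvalues of $CC^T$, with the same multiplicities.
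For lines $\ell$ and $h$, counting common neighbours gives
$$
(CC^T)_{\ell h}=
\begin{cases}
q+w^2(q-1) & \text{if } \ell=h,\\
w^2(q-2) & \text{if $\ell$ and $h$ are distinct and parallel},\\
1 & \text{otherwise.}
\end{cases}
$$
It follows that $\R^{\mathcal{L}}$ is the direct sum of the following eigenspaces of $CC^T$.
\begin{itemize}
\item The constant functions have eigenvalue $q^2+q+w^2(q-1)^2$. This space has dimension~$1$.
\item The functions that sum to zero on each parallel class have eigenvalue $q+w^2$. Call this space $Q$. It has dimension $(q+1)(q-1)=q^2-1$.
\item The functions that are constant on each parallel class and have total sum zero have eigenvalue $w^2(q-1)^2$. This space has dimension $q$.
\end{itemize}
As $w^2(q-1)^2<q$, these three eigenvalues are listed in strictly decreasing order.
Let $\lambda=\sqrt{q+w^2}$.
Then $\lambda I-A$ belongs to $\mathcal{O}(H_q)$ and has exactly one negative eigenvalue.
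Its kernel consists of the functions $f\in Q$, extended to $\mathcal{P}\cup\mathcal{L}'$ by $\lambda^{-1}C^Tf$.
In particular, letting $\beta=w/\lambda$, every $f$ in the kernel satisfies
$$
f(\ell')=\beta\sum_{h\parallel\ell,\ h\neq\ell}f(h)=-\beta f(\ell).
$$

Let $\Lambda$ be the diagonal matrix with entry $\beta$ on $\mathcal{L}'$ and entry $1$ elsewhere, and let $M=\Lambda(\lambda I-A)\Lambda$.
Then $M\in\mathcal{O}(H_q)$ has exactly one negative eigenvalue, and $\ker M=\Lambda^{-1}\ker(\lambda I-A)$.
So restriction to $\mathcal{L}$ is a bijection from $\ker M$ to $Q$, and $f(\ell')=-f(\ell)$ for all $f\in\ker M$.

Discard one line from each parallel class, let $a_1,\dots,a_{q^2-1}$ be the remaining lines, and let $b_i=a_i'$.
Any choice of values on the lines $a_i$ extends uniquely to a function in $Q$.
Therefore $M$ is $(q^2-1)$-antipodal.
\end{proof}

\section{Simulating a Clique in a Disc}

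We now construct a planar graph with $n$ vertices on its outer face, in which the interaction between each pair of these vertices can be adjusted independently.

Let $n\geq 3$, and let $p_1,\dots,p_n$ be distinct points in this cyclic order on the unit circle.
Draw all $\binom{n}{2}$ chords $p_ip_j$ as straight segments.
Let $D_n$ be the plane graph obtained by placing a vertex at every $p_i$, at every point where chords cross, and at the midpoint of every chord.
See Figure~\ref{Fig: Disc}.
We call $p_1,\dots,p_n$ the \emph{terminals}, and all other vertices \emph{inner} vertices.
No two terminals are adjacent, and every edge of $D_n$ lies on exactly one chord.

\begin{figure}[h]
\centering
\begin{tikzpicture}[thick]
\foreach \i in {1,...,5} {\coordinate (p\i) at ({18+72*\i}:2.4);}
\foreach \i/\j in {1/2,2/3,3/4,4/5,5/1,1/3,2/4,3/5,4/1,5/2}
  {\draw (p\i) -- (p\j) coordinate[midway] (m); \fill (m) circle (2pt);}
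\foreach \i in {1,...,5}
  {\fill ({54+72*\i}:0.917) circle (2pt);
   \draw[fill=white] (p\i) circle (4pt);
   \node at ({18+72*\i}:2.85) {$p_{\i}$};}
\end{tikzpicture}
\caption{The graph $D_5$, with terminals drawn in white.}
\label{Fig: Disc}
\end{figure}

Write $|e|$ for the Euclidean length of an edge $e$, and $d_{ij}$ for the length of the chord $p_ip_j$.
For each pair $i<j$, fix one edge $e_{ij}$ on the chord $p_ip_j$.
Given $0<t<1$ and a vector $c=(c_{ij})_{i<j}$ of positive reals, give each edge $e_{ij}$ the weight $c_{ij}t^{|e_{ij}|}$, and give every other edge $e$ the weight $t^{|e|}$.

Consider the resulting weighted adjacency matrix.
Let $A(c,t)$ be its principal submatrix on the inner vertices, and let $B(c,t)$ be its submatrix whose rows are the inner vertices and whose columns are the terminals.
Whenever $I-A(c,t)$ is invertible, define
$$
R(c,t)=B(c,t)^T\big(I-A(c,t)\big)^{-1}B(c,t)\in\Sym_n.
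$$

\begin{lemma}\label{Lemma: Disc}
Let $\Omega$ be a compact set of positive vectors $c$.
For all sufficiently small $t>0$, the matrix $I-A(c,t)$ is positive definite for every $c\in\Omega$.
Moreover, for all $i<j$, as $t\rightarrow 0^+$ we have
$$
t^{-d_{ij}}R_{ij}(c,t)\rightarrow c_{ij}
$$
in $C^1$ on $\Omega$, as functions of $c$.
\end{lemma}

\begin{proof}
Let $v$ be the order of $D_n$, let $\epsilon>0$ be the length of its shortest edge, and let $\kappa\geq 1$ be an upper bound for all coordinates of all $c\in\Omega$.
Choose $0<t_0<1$ with $v\kappa t_0^{\epsilon}\leq 1/2$, and let $t\leq t_0$.
Every row of the non-negative symmetric matrix $A(c,t)$ has sum at most $1/2$.
Hence $I-A(c,t)$ is positive definite, with inverse $\sum_{r\geq0}A(c,t)^r$.

It follows that $R_{ij}(c,t)$ is a sum over all walks $W$ from $p_i$ to $p_j$ whose internal vertices are inner, where each walk contributes the product of its edge weights.
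Let $|W|$ denote the Euclidean length of $W$. Then
\begin{equation}\label{Eq: Walks}
t^{-d_{ij}}R_{ij}(c,t)=\sum_W \pi_W(c)\,t^{|W|-d_{ij}},
\end{equation}
where $\pi_W$ is a monomial with coefficient $1$, whose degree is at most the number of steps of~$W$.

A polygonal curve from $p_i$ to $p_j$ has length at least $d_{ij}$, with equality only if it follows the chord without turning back.
So exactly one walk has $|W|=d_{ij}$.
This walk uses $e_{ij}$ once and uses none of the other chosen edges, so its term in \eqref{Eq: Walks} is $c_{ij}$.
Every other term contains a positive power of $t$, and so tends to $0$ in $C^1$ on $\Omega$.

It remains to justify taking the limit term by term.
At most $v^r$ of the walks have $r$ steps.
For such a walk $|W|-d_{ij}\geq \epsilon r-2$, and both $\pi_W$ and its partial derivatives are at most $r\kappa^r$ on $\Omega$.
Also $t^{|W|-d_{ij}}\leq t_0^{|W|-d_{ij}}$, as the exponent is non-negative.
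So the series \eqref{Eq: Walks}, and each of its termwise partial derivatives, is dominated for all $c\in\Omega$ and $t\leq t_0$ by
$$
\sum_{r\geq1}v^r\cdot r\kappa^r\cdot t_0^{\epsilon r-2}\leq t_0^{-2}\sum_{r\geq1}r2^{-r}<\infty.
$$
The lemma follows by dominated convergence.
\end{proof}

\section{The Colin de Verdi\`ere Number of Graphs on Surfaces}

The main result of this section is that an $n$-antipodal matrix can be given the strong Arnold property, with no loss of corank, at a cost of only $O(n\log n)$ in the genus.

\begin{theorem}\label{Thm: Gluing}
Let $n\geq 3$, and let $H$ be a connected graph such that $\mathcal{O}(H)$ contains an $n$-antipodal matrix.
Then there is a graph $G$ with $\mu(G)\geq n$ that embeds in an orientable surface of Euler genus at most
$$
|E(H)|-|V(H)|+1+(\lceil\log_2(n)\rceil+1)(n-1).
$$
\end{theorem}

We first describe $G$, and then prove the theorem through three lemmas.
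Fix an $n$-antipodal matrix $M_0\in\mathcal{O}(H)$, together with its vertices $a_1,\dots,a_n,b_1,\dots,b_n$.
Let $k=\lceil\log_2(n)\rceil$, and define $\sigma^0,\dots,\sigma^k\in\{-1,1\}^n$ as follows.
Every entry of $\sigma^0$ is $1$.
For $1\leq s\leq k$, let $\sigma^s_i=-1$ if and only if the $s^{\text{th}}$ binary digit of $i-1$ is $1$.
Distinct integers differ in some digit, so
\begin{equation}\label{Eq: Signs}
\{\sigma^s_i\sigma^s_j: 0\leq s\leq k\}=\{-1,1\}\qquad\text{for all } i\neq j.
\end{equation}

Take disjoint copies $D^0,\dots,D^k$ of $D_n$.
Form $G$ from $H$ and these copies by identifying the terminal $p_i$ of $D^s$ with $a_i$ if $\sigma^s_i=1$, and with $b_i$ if $\sigma^s_i=-1$.
The terminals of one copy go to distinct vertices, and every edge of $D_n$ has an inner end, so $G$ is simple.

\begin{lemma}\label{Lemma: Genus}
The graph $G$ embeds in an orientable surface of Euler genus at most $|E(H)|-|V(H)|+1+(k+1)(n-1)$.
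\end{lemma}

\begin{proof}
Form $G^*$ from $H$ by adding vertices $h_0,\dots,h_k$, and joining $h_s$ to the $n$ vertices of $H$ that are terminals of $D^s$.
Then $G^*$ is connected, with $|V(H)|+k+1$ vertices and $|E(H)|+(k+1)n$ edges.
At $h_s$, order the edges cyclically according to the order $p_1,\dots,p_n$ of the terminals.
At all other vertices choose any cyclic order.
By \eqref{Eq: Euler}, this embeds $G^*$ in an orientable surface whose Euler genus satisfies the required bound.

Thicken the star at $h_s$ to a closed disc, which meets the drawing of $H$ only in the $n$ leaves of the star, and has these leaves on its boundary.
The leaves occur on the boundary in the order $p_1,\dots,p_n$.
The discs can be chosen so that two of them meet only in common leaves.
As $D_n$ is drawn in a disc with its terminals on the boundary in this same order, we may erase the star at $h_s$ and draw $D^s$ in its place.
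Doing so for all $s$ gives an embedding of $G$ in the same surface.
\end{proof}

Next we define a family of matrices in $\mathcal{O}(G)$.
Let $E_s$ be the $n\times|V(H)|$ matrix that sends a function on $V(H)$ to its values at the terminals $p_1,\dots,p_n$ of $D^s$.
Let $U$ be the $|V(H)|\times n$ matrix such that $Ux$ is the unique $f\in\ker M_0$ with $f(a_i)=x_i$ for all $i$.
The columns of $U$ form a basis of $\ker M_0$, and as $M_0$ is $n$-antipodal,
\begin{equation}\label{Eq: Reading}
E_sU=\diag(\sigma^s).
\end{equation}

Our parameters are $\theta=(c^0,\dots,c^k,z)$, where each $c^s=(c^s_{ij})_{i<j}$ is a positive vector and $z\in\R^n$.
Given $\theta$, $0<t<1$, and $\delta>0$, write $A_s=A(c^s,t)$ and $B_s=B(c^s,t)E_s$, and let
$$
M(\theta,t,\delta)=
\begin{pmatrix}
M_0+\delta^2E_0^T\diag(z)E_0 & -\delta B_0^T & \cdots & -\delta B_k^T\\
-\delta B_0 & I-A_0 & & 0\\
\vdots & & \ddots & \\
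-\delta B_k & 0 & & I-A_k
\end{pmatrix}.
$$
Here the first block is indexed by $V(H)$, and the others by the inner vertices of $D^0,\dots,D^k$.
The matrix $E_0^T\diag(z)E_0$ is diagonal, so $M(\theta,t,\delta)\in\mathcal{O}(G)$.
When all the matrices $I-A_s$ are invertible, the Schur complement of the block formed by the inner vertices is $M_0+\delta^2N(\theta,t)$, where
$$
N(\theta,t)=E_0^T\diag(z)E_0-\sum_{s=0}^kE_s^TR(c^s,t)E_s.
$$

The next lemma shows that the effects of the $k+1$ discs on $\ker M_0$ can be made to cancel, while remaining adjustable in every direction.

\begin{lemma}\label{Lemma: Cancellation}
There exist $0<t<1$ and parameters $\theta_0$ such that $I-A_0,\dots,I-A_k$ are positive definite at $\theta_0$, and $\theta_0$ is a regular zero of the map
$$
\Phi(\theta)=U^TN(\theta,t)U\in\Sym_n.
$$
\end{lemma}

\begin{proof}
By \eqref{Eq: Reading}, the entries of $U^TN(\theta,t)U$ are
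\begin{equation}\label{Eq: Entries}
\Phi_{ii}=z_i-\sum_{s=0}^kR_{ii}(c^s,t)
\qquad\text{and}\qquad
\Phi_{ij}=-\sum_{s=0}^k\sigma^s_i\sigma^s_jR_{ij}(c^s,t)\quad (i<j).
\end{equation}
Write $\mathbf{c}=(c^0,\dots,c^k)$, and define maps $F_t$ and $F$ with values in $\R^{\binom{n}{2}}$ by
$$
F_t(\mathbf{c})_{ij}=\sum_{s=0}^k\sigma^s_i\sigma^s_j\,t^{-d_{ij}}R_{ij}(c^s,t)
\qquad\text{and}\qquad
F(\mathbf{c})_{ij}=\sum_{s=0}^k\sigma^s_i\sigma^s_j\,c^s_{ij}.
$$
The map $F$ is linear and surjective.
Consider the positive vector $\mathbf{c}^*$ whose coordinates are
$$
c^s_{ij}=\frac{1}{|\{r: 0\leq r\leq k,\ \sigma^r_i\sigma^r_j=\sigma^s_i\sigma^s_j\}|}.
$$
By \eqref{Eq: Signs}, the sum defining $F(\mathbf{c}^*)_{ij}$ has terms of both signs.
The positive terms add to $1$ and the negative terms add to $-1$.
So $\mathbf{c}^*$ is a regular zero of $F$.

Let $\Omega$ be a closed ball of positive vectors with centre $\mathbf{c}^*$.
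By Lemma~\ref{Lemma: Disc}, $F_t\rightarrow F$ in $C^1$ on $\Omega$, and for small $t$ every $I-A_s$ is positive definite throughout $\Omega$.
By Lemma~\ref{Lemma: Regular Zero}, we can fix such a $t$ for which $F_t$ has a regular zero $\mathbf{c}\in\Omega$.
For this $\mathbf{c}$, let $z_i=\sum_sR_{ii}(c^s,t)$, and let $\theta_0=(\mathbf{c},z)$.

For $i<j$ we have $\Phi_{ij}=-t^{d_{ij}}(F_t)_{ij}$, so \eqref{Eq: Entries} gives $\Phi(\theta_0)=0$.
As $DF_t(\mathbf{c})$ is surjective, a variation of $\mathbf{c}$ can produce any first order change in the off-diagonal entries of $\Phi$.
A variation of $z$ changes the diagonal entries arbitrarily and does not affect the others.
Hence $D\Phi(\theta_0)$ is surjective.
\end{proof}

\begin{lemma}\label{Lemma: Corank}
The graph $G$ satisfies $\mu(G)\geq n$.
\end{lemma}

\begin{proof}
Fix $t$ and $\theta_0$ as in Lemma~\ref{Lemma: Cancellation}, and write $N=N(\theta,t)$.
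Let $\Omega$ be a closed ball of parameters with centre $\theta_0$, on which every $I-A_s$ is positive definite.
Then $N$ is a smooth function of $\theta\in\Omega$, and it does not depend on $\delta$.

Let $P$ be a matrix whose columns form a basis of $(\ker M_0)^{\perp}$.
Then $P^TM_0P$ is invertible and has exactly one negative eigenvalue.
As $\Omega$ is compact, if $\delta$ is small enough, then for all $\theta\in\Omega$ the matrix
$$
C_\delta(\theta)=P^T(M_0+\delta^2N)P
$$
is also invertible with exactly one negative eigenvalue.
Since $M_0U=0$,
$$
\begin{pmatrix}U & P\end{pmatrix}^T(M_0+\delta^2N)\begin{pmatrix}U & P\end{pmatrix}
=
\begin{pmatrix}\delta^2\Phi & \delta^2U^TNP\\ \delta^2P^TNU & C_\delta\end{pmatrix}.
$$
The Schur complement of $C_\delta$ in this matrix is $\delta^2\Phi_\delta$, where
$$
\Phi_\delta=\Phi-\delta^2\,U^TNP\,C_\delta^{-1}P^TNU.
$$

Now apply \eqref{Eq: Schur} to $M(\theta,t,\delta)$ to eliminate the inner vertices, change basis by $(U\ P)$, and apply \eqref{Eq: Schur} again to eliminate $C_\delta$.
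This gives an invertible matrix $T_\delta(\theta)$, depending smoothly on $\theta\in\Omega$, such that
\begin{equation}\label{Eq: Congruence}
T_\delta^T\,M(\theta,t,\delta)\,T_\delta=\delta^2\Phi_\delta\oplus C_\delta\oplus(I-A_0)\oplus\dots\oplus(I-A_k).
\end{equation}

The matrices $N$ and $C_\delta^{-1}$, and their first derivatives in $\theta$, are bounded on $\Omega$ uniformly for small $\delta$.
Hence $\Phi_\delta\rightarrow\Phi$ in $C^1$ on $\Omega$ as $\delta\rightarrow 0^+$.
By Lemma~\ref{Lemma: Regular Zero}, we can fix a small $\delta>0$ for which $\Phi_\delta$ has a regular zero $\theta_1\in\Omega$.
Write $M(\theta)=M(\theta,t,\delta)$.

At $\theta_1$ the first block on the right of \eqref{Eq: Congruence} is the $n\times n$ zero matrix, the second block is invertible with exactly one negative eigenvalue, and the other blocks are positive definite.
So $M(\theta_1)$ has corank $n$ and exactly one negative eigenvalue.

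It remains to check the strong Arnold property.
Let $Y(\theta)$ consist of the first $n$ columns of $T_\delta(\theta)$.
By \eqref{Eq: Congruence}, the columns of $Y(\theta_1)$ form a basis of $\ker M(\theta_1)$, and for all $\theta\in\Omega$,
$$
Y(\theta)^TM(\theta)Y(\theta)=\delta^2\Phi_\delta(\theta).
$$
Differentiate this identity at $\theta_1$ in a direction $\xi$.
The two terms that involve the derivative of $Y$ vanish, because $M(\theta_1)Y(\theta_1)=0$.
What remains is
$$
Y(\theta_1)^T\big(DM(\theta_1)\xi\big)Y(\theta_1)=\delta^2D\Phi_\delta(\theta_1)\xi.
$$
Here $DM(\theta_1)\xi\in\mathcal{S}(G)$, as $M(\theta)$ lies in the vector space $\mathcal{S}(G)$ for all $\theta$.
Since $\theta_1$ is a regular zero, the right hand side takes every value in $\Sym_n$ as $\xi$ varies.
By Lemma~\ref{Lemma: SAP}, $M(\theta_1)$ has the strong Arnold property. Therefore $\mu(G)\geq n$.
\end{proof}

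\begin{proof}[Proof of Theorem~\ref{Thm: Gluing}]
The graph $G$ has the required embedding by Lemma~\ref{Lemma: Genus}, and $\mu(G)\geq n$ by Lemma~\ref{Lemma: Corank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Main}]
Let $q$ be a prime with $2q^3+2q^2\log_2(q)<g$, and let $n=q^2-1\geq 3$.
Apply Theorem~\ref{Thm: Gluing} to the graph $H_q$ from Lemma~\ref{Lemma: Core}.
We obtain a graph $G$ with $\mu(G)\geq q^2-1$, embedded in an orientable surface $\Sigma_0$ of Euler genus
\begin{align*}
g_0 &\leq (2q^3+q^2-q)-(3q^2+2q)+1+(2\log_2(q)+2)q^2\\
&\leq 2q^3+2q^2\log_2(q)<g.
\end{align*}
If $\Sigma$ is orientable, then it is obtained from $\Sigma_0$ by adding $(g-g_0)/2$ handles.
Otherwise it is obtained by adding $g-g_0\geq 1$ crosscaps.
These can be added inside a face of $G$, so $G$ embeds in $\Sigma$.
Hence $\mu(\Sigma)\geq q^2-1$.

By the prime number theorem, the largest prime with $2q^3+2q^2\log_2(q)<g$ satisfies $q=(1-o(1))(g/2)^{1/3}$.
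Thus $\mu(\Sigma)\geq(1-o(1))(g/2)^{2/3}$.
Finally, $m(\Sigma)\geq\mu(\Sigma)$ is Colin de Verdi\`ere's inequality \eqref{Eq: Sandwich}.
\end{proof}

\section{Future Work}

The growth exponents of $\mu(\Sigma)$ and $m(\Sigma)$ are now known to lie between $2/3$ and $1$, and we have not determined them.
In our construction the planar networks cost only $O(n\log n)$ in the genus, so the exponent $2/3$ comes entirely from Lemma~\ref{Lemma: Core}.
By Theorem~\ref{Thm: Gluing}, graphs with $O(n^{3/2-\epsilon})$ edges that admit $n$-antipodal matrices would improve it.

There is also a narrower form of Colin de Verdi\`ere's problem, in which the potential $V$ is required to be zero.
Theorem~\ref{Thm: Main} does not cover this case, as \eqref{Eq: Sandwich} allows a potential.
Can the first non-zero eigenvalue of the Laplace--Beltrami operator on a closed surface have multiplicity $g^{1/2+\epsilon}$ for some fixed $\epsilon>0$ and arbitrarily large $g$?

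The affine plane is used in Lemma~\ref{Lemma: Core} because it balances all pairs exactly, and we know of no way to achieve this with substantially fewer than $n^{3/2}$ edges.
This leads us to the following conjecture.

\begin{conjecture}
If $\Sigma$ is a surface with Euler genus $g$, then $\mu(\Sigma)=g^{2/3+o(1)}$.
\end{conjecture}

\end{document}
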